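\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H^1}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Removable sets for Lipschitz solutions]{Vitushkin's conjecture for Lipschitz solutions of $p$-Laplace type equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $1<p<\infty$, a compact planar set of finite length is removable for Lipschitz $p$-harmonic functions if and only if it is purely unrectifiable. The same holds for the minimal surface equation and for every equation $\Div\nabla F(\nabla u)=0$ with $F$ smooth and $D^2F>0$. This extends the theorem of David and Mattila on harmonic functions to nonlinear equations. In the removability statement we allow a coefficient whose $L^2$-mean oscillation satisfies a Dini type condition, and the proof uses neither singular integrals nor Menger curvature.
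\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the equation
\begin{equation}\label{eq}
\Div\big(a(x)A(\nabla u)\big)=0\quad\mbox{in}~\Omega\setminus E,
\end{equation}
where $\Omega\subset\R^2$ is open, $E\subset\Omega$ is compact, and $a$ is continuous and positive in $\Omega$. We take $A=\nabla F$, with $F$ of one of the following types:
\begin{itemize}
\item[(P)] $F(\xi)=|\xi|^p/p$ with $1<p<\infty$;
\item[(S)] $F\in C^\infty(\R^2)$ and $D^2F(\xi)$ is positive definite for every $\xi$.
\end{itemize}
Type (S) includes $(|\xi|^2+s^2)^{p/2}/p$ for $s>0$ and $p\geq1$, and in particular the area integrand. Solutions are understood in the weak sense. We call $E$ \emph{removable} if every locally Lipschitz function on a neighborhood $\Omega$ of $E$ which solves \eqref{eq} is a solution in all of $\Omega$. The set $E$ is \emph{purely unrectifiable} if it meets every $C^1$ curve in a set of length zero.

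Kilpel\"ainen and Zhong \cite{KZ} proved that a closed set in $\R^n$ is removable for $p$-harmonic functions of class $C^{0,\alpha}$, $0<\alpha<1$, exactly when its Hausdorff measure of dimension $n-p+\alpha(p-1)$ vanishes. Classes $C^{1,\alpha}$ were treated by Pokrovskii \cite{Po}. At the Lipschitz endpoint, sets of length zero are removable, but Hausdorff measure does not decide the question even for $p=2$.

For bounded analytic functions, Vitushkin conjectured that a set of finite length is removable if and only if it is purely unrectifiable. Necessity follows from Calder\'on's theorem \cite{Ca} and a duality argument \cite{DO,Uy}. Sufficiency was proved by Mattila, Melnikov, and Verdera \cite{MMV} for Ahlfors regular sets and by David \cite{Da98} in general. The version for Lipschitz harmonic functions is due to David and Mattila \cite{DM} in the plane and to Nazarov, Tolsa, and Volberg \cite{NTV} in higher dimensions. See \cite{MMPT} for related results on linear operators with coefficients of Dini mean oscillation type. All these works represent the solution by a singular integral. For $p\neq2$, rectifiability theorems are known for $p$-harmonic measure \cite{HLMN}, where the solution is positive and vanishes on $E$. To our knowledge, neither half of Vitushkin's characterization was known for general Lipschitz $p$-harmonic functions.

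If $\cH(E)<\infty$, a Lipschitz solution of \eqref{eq} satisfies an equation with measure data,
\begin{equation}\label{mu}
\Div\big(aA(\nabla u)\big)=\mu=h\,\cH|_E\quad\mbox{in}~\Omega,
\end{equation}
with $h$ bounded; see Lemma \ref{lem-div}. The gradient potential estimates of \cite{DuM,DZ,XZ} involve the integral of a power of $|\mu|(B_t(x))/t$ against $dt/t$. For the measure in \eqref{mu} this integral diverges at $|\mu|$-almost every point. Our main theorem says that boundedness of the gradient is then a matter of geometry.

\begin{theorem}[Characterization of removable sets]\label{thm-main}
Let $F$ be of type {\rm(P)} or {\rm(S)} and let $a\equiv1$. A compact set $E\subset\R^2$ with $\cH(E)<\infty$ is removable if and only if it is purely unrectifiable.
\end{theorem}

In particular, among sets of finite length, removability does not depend on $p$. Theorem \ref{thm-main} is the combination of Theorems \ref{thm-rect} and \ref{thm-exist} below.

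\subsection{Removable sets}
Set $d(x)=\dist(x,E)$, write $(a)_B$ for the average of $a$ over $B$, and define
\[
\omega(x,r)=\Big(\fint_{B_r(x)}|a-(a)_{B_r(x)}|^2\Big)^{1/2}.
\]

\begin{assumption}\label{assump}
The function $\omega(x,d(x)/2)/d(x)$ is integrable over $U\setminus E$ for some neighborhood $U$ of $E$.
\end{assumption}

\begin{theorem}[Rectifiability]\label{thm-rect}
Let $\cH(E)<\infty$, let Assumption \ref{assump} hold, and let $u$ be locally Lipschitz in $\Omega$ and solve \eqref{eq}. Then the set $\{x\in E:h(x)\neq0\}$ is countably $1$-rectifiable. In particular, $E$ is removable if it is purely unrectifiable.
\end{theorem}

\begin{corollary}\label{coro}
A purely unrectifiable compact set $E$ of finite length is removable in each of the following cases:

(i) $a\in W^{1,1}_{\rm loc}(\Omega)$;

(ii) $\int_0^{r_0}\sup_{x\in U}\omega(x,r)\,\frac{dr}{r}<\infty$ for some $r_0>0$ and some neighborhood $U$ of $E$, and $|\{d<r\}|\leq Cr$ for $0<r<1$.
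\end{corollary}

The last condition holds for Ahlfors regular sets, such as the four-corner Cantor set.

The proof of Theorem \ref{thm-rect} handles the coefficient $a$ by the comparison idea of Xu and Zhao \cite[Lemma 2.1]{XZ}: if the gradient is estimated in $L^\infty$, then freezing the coefficient costs only its $L^2$-mean oscillation. They sum these errors over concentric balls. We sum them over the Whitney discs of $E$, and find that every conservation law of the frozen equation holds across $E$ up to a measure and a negligible error. After a blow-up, all these measures become proportional. A second comparison and a Campanato iteration, in which the measure is controlled by the mean oscillation of the gradient, then lead to a classification of the blow-ups.

\begin{remark}
The conservation laws come from the classical hodograph method. Blowing up at common Lebesgue points of entropy productions is an idea of De Lellis, Otto, and Westdickenberg \cite{DLO,DOW}. Blow-ups and the maximum principle were applied to analytic capacity by Mattila \cite{Ma85}. For $p=2$ our conservation laws are the powers of $\partial_1u-i\partial_2u$; the square of the Cauchy transform was used by Jaye and Nazarov \cite{JN} in their proof of the theorem of \cite{MMV}. Our argument is two-dimensional, and we make no claim in higher dimensions.
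\end{remark}

\subsection{Non-removable sets}
The converse does not require finite length.

\begin{theorem}[Existence of singular Lipschitz solutions]\label{thm-exist}
Let $F$ be of type {\rm(P)} or {\rm(S)}, and let $E$ be a compact set which is not purely unrectifiable. Then there is a Lipschitz function $u$ on $\R^2$ such that $\Div A(\nabla u)$ is a nonzero nonnegative measure supported in $E$.
\end{theorem}

Here we write a function of $\nabla u$ as a Cauchy integral over a curve that depends on $u$, and combine the duality argument of \cite{DO,Uy} with a fixed point theorem.

Section \ref{sec-laws} contains the comparison estimate and the conservation laws. In Section \ref{sec-rect} we classify the blow-ups and prove Theorem \ref{thm-rect} and Corollary \ref{coro}. Theorem \ref{thm-exist} is proved in Section \ref{sec-exist}.

\section{Conservation laws across a set of finite length}\label{sec-laws}

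After shrinking $\Omega$, we may assume that $|\nabla u|\leq M$ and $\Lambda^{-1}\leq a\leq\Lambda$. In case (S) we modify $F$ outside $B_{M+1}$, by cutting it off and adding a convex radial function, so that $D^2F$ is bounded and uniformly positive. In that case we put $p=2$. In Sections \ref{sec-laws} and \ref{sec-rect}, constants may depend on $F$, $M$, and $\Lambda$.

\subsection{Main auxiliary estimates}
With $V(\xi)=|\xi|^{(p-2)/2}\xi$, we have the standard equivalences
\begin{equation}\label{mono}
\begin{split}
(A(\xi)-A(\eta))\cdot(\xi-\eta)&\simeq|A(\xi)-A(\eta)|\,|\xi-\eta|\\
&\simeq|V(\xi)-V(\eta)|^2\simeq(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2.
\end{split}
\end{equation}
Define
\[
\phi_v(x,r)=\fint_{B_r(x)}\big|V(\nabla v)-(V(\nabla v))_{B_r(x)}\big|^2 .
\]
We call $v$ \emph{$A$-harmonic} if $\Div A(\nabla v)=0$. There is $\alpha_0>0$ such that every $A$-harmonic function in $B_r(x)$ satisfies
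\begin{equation}\label{decay}
\sup_{B_{r/2}(x)}|\nabla v|^p\leq C\fint_{B_r(x)}|\nabla v|^p,\qquad
\phi_v(x,\tau r)\leq C\tau^{\alpha_0}\phi_v(x,r)\quad(0<\tau<1).
\end{equation}
See \cite{DSV} for (P); for (S) apply De Giorgi's theorem to $\partial_kv$. Moreover, $\partial_1v-i\partial_2v$ is quasiregular \cite{BI,Man}. Thus, in a connected open set, $\nabla v$ is either constant or an open and discrete map. The function $v$ is smooth, except possibly at its critical points in case (P).

The first lemma is the estimate of Xu and Zhao in the form we need.

\begin{lemma}\label{lem-freeze}
Let $B=B_{2r}(x)\subset\Omega\setminus E$, and let $v\in u+W^{1,p}_0(B)$ be $A$-harmonic. Then, for a constant $R=R(F,M,\Lambda)>M$,
\[
\fint_B|V(\nabla u)-V(\nabla v)|^2\leq C\omega(x,2r)^2,\qquad \sup_{B_r(x)}|\nabla v|<R.
\]
\end{lemma}

\begin{proof}
Testing both equations with $u-v$ gives
\[
(a)_B\int_B(A(\nabla u)-A(\nabla v))\cdot\nabla(u-v)=\int_B((a)_B-a)A(\nabla u)\cdot\nabla(u-v).
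\]
For $|\xi|\leq M$, $\eta\in\R^2$, and $\varepsilon>0$, we have
\[
|A(\xi)|\,|\xi-\eta|\leq C_\varepsilon|V(\xi)-V(\eta)|+\varepsilon|V(\xi)-V(\eta)|^2 .
\]
This follows from \eqref{mono} for bounded $\eta$, and from $p>1$ for large $\eta$. Since $a$ is bounded, \eqref{mono} and Young's inequality give the first estimate. The second then follows from \eqref{decay}.
\end{proof}

\begin{lemma}\label{lem-compact}
Let $v_j$ be uniformly Lipschitz in a disc and converge uniformly to $v$. Suppose that $a_j$ converges uniformly to a positive constant and that $\Div(a_jA(\nabla v_j))$ are measures of uniformly bounded variation. Then $\nabla v_j\to\nabla v$ in measure.
\end{lemma}

\begin{proof}
Let $\varphi\geq0$ be a cut-off function. Testing with $\varphi(v_j-v)$, we find that $\int\varphi a_jA(\nabla v_j)\cdot\nabla(v_j-v)\to0$. By weak convergence, the same holds with $A(\nabla v)$ in place of $A(\nabla v_j)$. Subtract and use \eqref{mono}.
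\end{proof}

\begin{lemma}\label{lem-div}
Let $\cH(E)<\infty$ and let $X$ be a bounded vector field in an open set $U\supset E$. If $\Div X=f$ in $U\setminus E$ with $f\in L^1(U)$, then $\Div X=f+h_X\cH|_E$ in $U$ for a bounded function $h_X$.
\end{lemma}

\begin{proof}
Let $\psi\in C_0^\infty(U)$. Cover $E\cap\supp\psi$ by finitely many open discs of radii $\rho_j<\varepsilon$ with $\sum\rho_j\leq\cH(E\cap\supp\psi)+\varepsilon$. Choose a Lipschitz function $0\leq\zeta\leq1$ which equals $1$ on these discs, vanishes outside the doubled discs, and satisfies $\int|\nabla\zeta|\leq C\sum\rho_j$. Then
\[
\langle\Div X-f,\psi\rangle=-\int X\cdot\nabla(\zeta\psi)-\int f\zeta\psi .
\]
Letting $\varepsilon\to0$, we bound the left-hand side by $C\|X\|_\infty\|\psi\|_\infty\cH(E\cap\supp\psi)$. The lemma follows.
\end{proof}

\subsection{Conservation laws and blow-ups}
For a vector field $\Phi$ and $\xi\neq\eta$, set
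\[
L_{\xi,\eta}(\Phi)=\frac{(\Phi(\eta)-\Phi(\xi))\cdot(\eta-\xi)}{(A(\eta)-A(\xi))\cdot(\eta-\xi)} .
\]
The function $v=\max\{\xi\cdot x,\eta\cdot x\}$ satisfies
\begin{equation}\label{wedge}
\Div\Phi(\nabla v)=L_{\xi,\eta}(\Phi)\Div A(\nabla v).
\end{equation}
We denote the rows of the stress-energy tensor by $T_k(\xi)=\xi_kA(\xi)-F(\xi)e_k$, $k=1,2$.

\begin{lemma}\label{lem-laws}
There is a countable family $\mathcal F$ of vector fields on $\overline{B_R}$, containing $T_1$ and $T_2$, with the following properties.

(i) If $\Phi\in\mathcal F$ and $v$ is $A$-harmonic with $|\nabla v|<R$, then $\Div\Phi(\nabla v)=0$.

(ii) Each $\Phi\in\mathcal F$ satisfies $|\Phi(\xi)-\Phi(\eta)|\leq C_\Phi|V(\xi)-V(\eta)|$.

(iii) For distinct $\xi,\eta\in\overline{B_M}$, the point $(L_{\xi,\eta}(T_1),L_{\xi,\eta}(T_2))$ lies in the open segment $(\xi,\eta)$, and the values of $L_{\xi,\eta}$ on $\mathcal F$ determine the set $\{\xi,\eta\}$.
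\end{lemma}

\begin{proof}
We choose continuous fields, smooth except at the origin in case (P), such that
\begin{equation}\label{sym}
\tfrac12(D\Phi+D\Phi^T)=\alpha D^2F
\end{equation}
for a scalar function $\alpha$. For $T_k$ this holds with $\alpha=\xi_k$. By \eqref{sym}, $\Div\Phi(\nabla v)=\alpha(\nabla v)\Div A(\nabla v)$, away from the critical points in case (P). Unless $v$ is constant these are isolated, so Lemma \ref{lem-div} gives (i).

Let $n=(\eta-\xi)/|\eta-\xi|$. Integrating \eqref{sym} along the segment gives $L_{\xi,\eta}(\Phi)=\int\alpha\,dm_{\xi,\eta}$, where $m_{\xi,\eta}$ is the probability measure on $[\xi,\eta]$ with density proportional to $D^2F\,n\cdot n$. The point in (iii) is the barycenter of $m_{\xi,\eta}$, so it lies in $(\xi,\eta)$. Below, $J$ is the rotation by $\pi/2$.

{\bf Case 1: type (P).} For $k\geq1$, let $\gamma_k\geq1$ be the positive root of $\gamma(\gamma+p-2)=(p-1)k^2$. In polar coordinates $\xi=\rho e^{i\vartheta}$, define the complex vector fields
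\[
\Phi_k(\xi)=\rho^{\gamma_k+p-2}e^{ik\vartheta}\Big((p-1)\xi-i\frac{\gamma_k}{k}J\xi\Big).
\]
In the polar frame, $D^2F=\rho^{p-2}\operatorname{diag}(p-1,1)$, and differentiation gives \eqref{sym} with $\alpha=(\gamma_k+p-1)\rho^{\gamma_k}e^{ik\vartheta}$. Let $\mathcal F$ consist of $T_1$, $T_2$, and the real and imaginary parts of the $\Phi_k$. Each $\Phi\circ V^{-1}$ is smooth away from $0$ and homogeneous of degree at least $2$, so (ii) holds.

Suppose that $L_{\xi,\eta}=L_{\xi',\eta'}$ on $\mathcal F$, and that $\xi$ has the largest modulus of the four points. Since $\gamma_k/k\to\sqrt{p-1}$,
\[
|\xi|^{-\gamma_k}L_{\xi,\eta}(\Phi_k)=\sum_{\zeta\in\{\xi,\eta\},\ |\zeta|=|\xi|}C_\zeta e^{ik\arg\zeta}+o(1)\quad\mbox{as}~k\to\infty,
\]
where $C_\zeta$ is a nonzero multiple of $(p-1)\zeta\cdot n-i\sqrt{p-1}\,J\zeta\cdot n\neq0$. The analogous expansion holds for $\xi',\eta'$. Multiplying by $e^{-ik\arg\xi}$ and taking Ces\`aro means, we see that $\xi\in\{\xi',\eta'\}$, say $\xi'=\xi$. The two barycenters agree, so $\eta$ and $\eta'$ lie on the same ray from $\xi$. The barycenter of $m_{\xi,\eta}$ is strictly monotone as $\eta$ moves along this ray. Hence $\eta=\eta'$.

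{\bf Case 2: type (S).} Let $\mathcal L=\Div(\operatorname{cof}D^2F\,\nabla\,\cdot\,)$. If $\alpha\in C^\infty(\overline{B_R})$ and $\mathcal L\alpha=0$, there is $\beta$ with $\nabla\beta=J\operatorname{cof}D^2F\,\nabla\alpha$. The rows of $\alpha D^2F+\beta J$ are then curl free, so this matrix equals $D\Phi$ for a smooth $\Phi$ satisfying \eqref{sym}. Let $\mathcal F$ consist of $T_1$, $T_2$, and the fields obtained from a countable set of such $\alpha$ which is dense in the supremum norm. Then (ii) is clear.

Suppose that $L_{\xi,\eta}=L_{\xi',\eta'}$ on $\mathcal F$. Then $m=m_{\xi,\eta}-m_{\xi',\eta'}$ annihilates all the solutions $\alpha$. Solve $\mathcal LG=m$ with $G\in W^{1,2}_0(B_{2R})$. For $\psi\in C_0^\infty(B_{2R}\setminus\overline{B_R})$, solve $\mathcal L\alpha=\psi$ in the same space. Then $\int G\psi=\int\alpha\,dm=0$, so $G=0$ outside $B_R$. Two segments do not disconnect $B_{2R}$, so unique continuation gives $G=0$ almost everywhere. Hence $m=0$, and the segments coincide.
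\end{proof}

\begin{definition}
Given $L:\mathcal F\to\R$, let $\cS_L$ be the set of functions $v$ on $\R^2$ with Lipschitz constant at most $M$ such that $\sigma_v:=\Div A(\nabla v)$ is a nonnegative measure and
\[
\Div\Phi(\nabla v)=L(\Phi)\sigma_v\quad\mbox{for all}~\Phi\in\mathcal F.
\]
\end{definition}

Write $v_{x,r}(y)=(v(x+ry)-v(x))/r$ and $E_{x,r}=(E-x)/r$. The class $\cS_L$ is invariant under $v\mapsto v_{x,r}$. Testing with a cut-off function gives $\sigma_v(B_r(x))\leq Cr$. By Lemma \ref{lem-compact}, $\cS_L$ is therefore closed under locally uniform convergence, and the gradients then converge locally in measure.

\begin{prop}\label{prop-blow}
Under the assumptions of Theorem \ref{thm-rect}, for $\cH$-almost every $x\in E$ with $h(x)>0$ there is $L:\mathcal F\to\R$ with the following property. Every sequence $r_j\to0$ has a subsequence along which
\[
u_{x,r_j}\to v\in\cS_L\quad\mbox{locally uniformly},\qquad \cH|_{E_{x,r_j}}\rightharpoonup\frac{a(x)}{h(x)}\sigma_v .
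\]
At least one such limit $v$ is not affine.
\end{prop}

\begin{proof}
Take a Whitney cover of $\R^2\setminus E$ by discs $D_i=B_{r_i}(x_i)$ of bounded overlap, with $r_i=d(x_i)/8$. Let $\varphi_i\in C_0^\infty(D_i)$ be a partition of unity with $|\nabla\varphi_i|\leq C/r_i$. We work in a small neighborhood $U$ of $E$ and keep only the discs that meet $U$. Let $v_i$ be the function of Lemma \ref{lem-freeze} on $B_{2r_i}(x_i)$. For $\Phi\in\mathcal F$, set
\[
X=\sum_i\varphi_i\Phi(\nabla v_i),\qquad g_\Phi=\sum_ir_i^{-1}|\Phi(\nabla v_i)-\Phi(\nabla u)|\,1_{D_i}.
\]
If $y\in D_i$, then $B_{2r_i}(x_i)\subset B_{d(y)/2}(y)$ and $d(y)\simeq r_i$. By Lemma \ref{lem-freeze}, Lemma \ref{lem-laws}(ii), and Assumption \ref{assump},
\[
\int g_\Phi\leq C\sum_ir_i\,\omega(x_i,2r_i)\leq C\sum_i\int_{D_i}\frac{\omega(y,d(y)/2)}{d(y)}\,dy<\infty .
\]
By Lemma \ref{lem-laws}(i), in $U\setminus E$ we have $\Div X=\sum_i\nabla\varphi_i\cdot(\Phi(\nabla v_i)-\Phi(\nabla u))$. Since $X$ is bounded, Lemma \ref{lem-div} gives
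\begin{equation}\label{prod}
\Div X=f_\Phi+h_\Phi\cH|_E\ \mbox{ in }U,\qquad|f_\Phi|\leq Cg_\Phi,\qquad|X-\Phi(\nabla u)|\leq d\,g_\Phi .
\end{equation}

By the standard density theorems \cite{Ma}, $\cH$-almost every $x\in E$ is a Lebesgue point of $h$ and of all the $h_\Phi$ with respect to $\cH|_E$, and satisfies
\[
0<\limsup_{r\to0}\frac{\cH(E\cap B_r(x))}{r}<\infty,\qquad\lim_{r\to0}\frac1r\int_{B_r(x)}g_\Phi=0\quad\mbox{for all}~\Phi\in\mathcal F.
\]
Fix such a point. Along a subsequence, $u_{x,r_j}\to v$ and $\cH|_{E_{x,r_j}}\rightharpoonup\nu$. By \eqref{mu} and Lemma \ref{lem-compact}, the gradients converge locally in measure. Since $d\leq r$ in $B_r(x)$, both error terms in \eqref{prod} tend to zero in $L^1_{\rm loc}$ after rescaling. Hence
\[
a(x)\Div A(\nabla v)=h(x)\nu,\qquad\Div\Phi(\nabla v)=h_\Phi(x)\nu .
\]
Thus $v\in\cS_L$ with $L(\Phi)=a(x)h_\Phi(x)/h(x)$. Since the upper density is positive, $\nu\neq0$ for some sequence.
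\end{proof}

\section{Rectifiability of the measure}\label{sec-rect}

\subsection{Classification of the blow-ups}
Fix $L$, and put $\mathbf c=(L(T_1),L(T_2))$.

\begin{lemma}\label{lem-C1}
If $v\in\cS_L$ is $C^1$ in an open set, then $(\nabla v-\mathbf c)\sigma_v=0$ in that set.
\end{lemma}

\begin{proof}
Let $D_tv=(v(\cdot+te_k)-v)/t$, and let $\varphi\geq0$ be a test function supported in the set. Then
\[
-\int\varphi D_tv\,d\sigma_v=\int D_tv\,A(\nabla v)\cdot\nabla\varphi+\int\varphi A(\nabla v)\cdot D_t\nabla v .
\]
By convexity, $A(\nabla v)\cdot D_t\nabla v\leq D_t(F(\nabla v))$ for $t>0$, and the reverse inequality holds for $t<0$. Letting $t\to0$ from both sides, we obtain
\[
-\int\varphi\,\partial_kv\,d\sigma_v=\int T_k(\nabla v)\cdot\nabla\varphi=-\mathbf c_k\int\varphi\,d\sigma_v.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-eps}
For every $\xi_0\in\overline{B_M}\setminus\{\mathbf c\}$ there is $\varepsilon>0$ such that, if $v\in\cS_L$ and
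\[
\fint_{B_{2r}(x_0)}|V(\nabla v)-V(\xi_0)|^2\leq\varepsilon,
\]
then $\sigma_v(B_r(x_0))=0$.
\end{lemma}

\begin{proof}
Let $\kappa=|\xi_0-\mathbf c|/2$. Constants in this proof may depend on $\kappa$.

{\bf Step 1: an excess estimate.} Consider a disc $B_\rho(x)$, write $\phi=\phi_v(x,\rho)$, and define $\xi\in\overline{B_M}$ by $V(\xi)=(V(\nabla v))_{B_\rho(x)}$. Suppose that $|\xi-\mathbf c|\geq\kappa$. Set
\[
\widetilde T_k(\eta)=(\eta_k-\xi_k)(A(\eta)-A(\xi))-\big(F(\eta)-F(\xi)-A(\xi)\cdot(\eta-\xi)\big)e_k .
\]
Up to a constant, $\widetilde T_k(\eta)-T_k(\eta)+\xi_kA(\eta)$ equals $(A(\xi)\cdot\eta)e_k-\eta_kA(\xi)$, which is divergence free when $\eta$ is a gradient. Therefore
\[
\Div\widetilde T_k(\nabla v)=(\mathbf c_k-\xi_k)\sigma_v.
\]
By convexity and \eqref{mono}, $|\widetilde T_k(\eta)|\leq C|V(\eta)-V(\xi)|^2$. Testing with a cut-off function gives
\begin{equation}\label{mass}
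\sigma_v(B_{\rho/2}(x))\leq C\rho\,\phi .
\end{equation}

Let $w$ be $A$-harmonic in $B=B_{\rho/2}(x)$ with $w=v$ on $\partial B$, and let $q=p+2$. On $\overline{B_M}$ we have $|\eta-\xi|^q\leq C|V(\eta)-V(\xi)|^2$. Comparison of $w$ with affine functions and Morrey's inequality yield
\[
\sup_B|w-v|\leq\operatorname*{osc}_{y\in B}\,(v(y)-\xi\cdot y)\leq C\rho\,\phi^{1/q}.
\]
Testing the equations with $w-v$ and using \eqref{mass}, we get
\[
\int_B|V(\nabla v)-V(\nabla w)|^2\leq C\int_B|w-v|\,d\sigma_v\leq C\rho^2\phi^{1+1/q}.
\]
Together with \eqref{decay} for $w$, this gives
\begin{equation}\label{excess}
\phi_v(x,\tau\rho)\leq C\big(\tau^{\alpha_0}+\tau^{-2}\phi^{1/q}\big)\phi,\qquad0<\tau<1/2 .
\end{equation}

{\bf Step 2: iteration.} Fix $\tau$ with $C\tau^{\alpha_0}\leq1/4$. For $x\in B_r(x_0)$, let $\phi_j$ and $\xi^j$ be the quantities of Step 1 for the radius $\tau^jr$. Then
\[
\phi_0\leq4\varepsilon,\qquad|V(\xi^0)-V(\xi_0)|\leq2\sqrt\varepsilon,\qquad|V(\xi^{j+1})-V(\xi^j)|\leq\tau^{-1}\phi_j^{1/2}.
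\]
If $\varepsilon$ is small, \eqref{excess} gives by induction $\phi_j\leq2^{2-j}\varepsilon$ and $|\xi^j-\mathbf c|\geq\kappa$ for all $j$. By Campanato's theorem, $\nabla v$ is continuous in $B_r(x_0)$, and $|\nabla v-\mathbf c|\geq\kappa$ there. Lemma \ref{lem-C1} completes the proof.
\end{proof}

We shall also use the strong maximum principle in the following form. If $v\in\cS_L$ lies below an affine function $\ell$ in a domain and touches it there, then $v=\ell$ in that domain. Indeed, $v-\ell$ is a subsolution of the linear equation with matrix $\int_0^1D^2F(\nabla\ell+t\nabla(v-\ell))\,dt$. This matrix is bounded and uniformly elliptic, unless $F$ is of type (P) and $\nabla\ell=0$. In that case we use the strong maximum principle for $p$-subharmonic functions.

\begin{prop}\label{prop-class}
Suppose that $\cS_L$ contains a function which is not affine. Then there are $\xi^-\neq\xi^+$, depending only on $L$, such that every non-affine $v\in\cS_L$ has the form
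\[
v(x)=\max\{\xi^-\cdot x+t^-,\ \xi^+\cdot x+t^+\},\qquad t^\pm\in\R .
\]
\end{prop}

\begin{proof}
Let $v\in\cS_L$ be non-affine. Then $\sigma_v\neq0$, because by \eqref{decay} an entire Lipschitz $A$-harmonic function is affine. Let $K$ be the convex hull of the essential range of $\nabla v$. All limits of rescalings of $v$ belong to $\cS_L$ and have their gradients in $K$. The compact set $K$ has at least two extreme points. Let $\xi\neq\mathbf c$ be one of them; it belongs to the essential range.

{\bf Step 1: a limit which is affine in a half-plane.} Choose Lebesgue points $x_j$ of $\nabla v$ with $\mathbf c\neq\nabla v(x_j)\to\xi$. By Lemma \ref{lem-eps}, $r_j=\dist(x_j,\supp\sigma_v)>0$. A subsequence of $v_{x_j,r_j}$ converges to some $v_1$. These functions are $A$-harmonic in $B_1$, so $\nabla v_1(0)=\xi$ by \eqref{decay}. Since $\xi$ is not an interior point of $K$, the map $\nabla v_1$ is not open in $B_1$. Hence $\nabla v_1\equiv\xi$ in $B_1$.

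The support of the measure of $v_{x_j,r_j}$ contains a point $y_j\in\partial B_1$, and we may assume that $y_j\to n$. Apply Lemma \ref{lem-eps} at $y_j$ with $\xi_0=\xi$, and let $j\to\infty$. This gives
\[
\fint_{B_r(n)}|V(\nabla v_1)-V(\xi)|^2\geq\varepsilon\quad\mbox{for all}~r>0 .
\]
Let $v_2$ be a blow-up of $v_1$ at $n$. Then $w=v_2-\xi\cdot x$ vanishes in $\{x\cdot n\leq0\}$, but not identically.

{\bf Step 2: a limit with two slopes.} Let
\[
t=\sup_{x\cdot n>0}\frac{w(x)}{x\cdot n}\leq 2M.
\]
We have $t>0$, since otherwise $w\leq0$ and the strong maximum principle gives $w\equiv0$. Take a maximizing sequence $z_j$, and rescale $v_2$ with center $z_j-(z_j\cdot n)n$ and radius $z_j\cdot n$. A subsequence converges to $v_3=\xi\cdot x+w_3$. Here $w_3=0$ in $\{x\cdot n\leq0\}$, and $w_3\leq t\,x\cdot n$ in $\{x\cdot n>0\}$ with equality at $x=n$. By the strong maximum principle,
\[
v_3=\max\{\xi\cdot x,(\xi+tn)\cdot x\}.
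\]
By \eqref{wedge}, $L=L_{\xi,\xi+tn}$ on $\mathcal F$.

{\bf Step 3: conclusion.} By Step 2 and Lemma \ref{lem-laws}(iii), there is a unique pair $\{\xi^-,\xi^+\}$ with $L=L_{\xi^-,\xi^+}$. Moreover, $\mathbf c\in(\xi^-,\xi^+)$, and every extreme point of $K$ is one of $\xi^-,\xi^+,\mathbf c$. Thus $K\subset[\xi^-,\xi^+]$, so $v(x)=\xi^-\cdot x+g(e\cdot x)$, where $e$ is the direction of $\xi^+-\xi^-$. Since $\sigma_v\geq0$ and $A$ is strictly monotone, $g$ is convex.

If $g'$ were continuous, Lemma \ref{lem-C1} would make it locally constant wherever $\nabla v\neq\mathbf c$. It would then take only countably many values, and so be constant. Hence $g'$ has a jump. Blowing up at the jump and using \eqref{wedge}, we see that the one-sided values of $\nabla v$ there are $\xi^-$ and $\xi^+$. Since $g'$ is monotone and $K\subset[\xi^-,\xi^+]$, the gradient takes no other value.
\end{proof}

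\subsection{Proof of Theorem \ref{thm-rect}}
Replacing $u$ by $-u$ and $F(\xi)$ by $F(-\xi)$ changes the sign of $h$, so it suffices to treat $\{h>0\}$. Fix $x$ as in Proposition \ref{prop-blow}. By Proposition \ref{prop-class}, there are $\theta>0$ and a line $P$ through the origin such that every limit of $\cH|_{E_{x,r}}$ as $r\to0$ is either zero or $\theta\cH|_{P'}$, with $P'$ parallel to $P$. At least one limit is nonzero. We claim that the only limit is $\theta\cH|_P$.

Consider the continuous function
\[
D(r)=\frac1r\int_E\Big(1-\frac{|y-x|}{r}\Big)_+\,d\cH(y).
\]
Let $k(s)=\int_\R(1-\sqrt{s^2+y^2})_+\,dy$. Then $k(0)=1$, $k$ is strictly decreasing on $[0,1]$, and $k=0$ on $[1,\infty)$. If the limit along $r_j$ is $\theta\cH|_{P'}$ and $s=\dist(0,P')$, then
\begin{equation}\label{profile}
D(\rho r_j)\to\theta k(s/\rho)\quad\mbox{locally uniformly in}~\rho>0 .
\end{equation}
Since $\rho$ can be arbitrarily large, $\limsup_{r\to0}D(r)=\theta$.

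Suppose that $D(R_j)\to\theta_0<\theta$ for some $R_j\to0$, and fix $\theta_1\in(\theta_0,\theta)$. For large $j$, let $r_j$ be the largest $r<R_j$ with $D(r)=\theta_1$. Then $D\leq\theta_1$ on $[r_j,R_j]$. Along a subsequence, \eqref{profile} holds with $\theta k(s)=\theta_1$. Hence $0<s<1$, and $\theta k(s/\rho)>\theta_1$ for $\rho>1$. If $R_j/r_j$ has a bounded subsequence, then \eqref{profile} gives $\theta_0\geq\theta_1$. Otherwise $D(2r_j)\leq\theta_1$ for large $j$, and so $\theta k(s/2)\leq\theta_1$. Both are impossible.

Therefore $D(r)\to\theta$, which proves the claim. Thus $E$ has an approximate tangent line at $\cH$-almost every point of $\{h>0\}$. By \cite[Theorem 15.19]{Ma}, this set is rectifiable. If $E$ is purely unrectifiable, it follows that $\mu=0$. \qed

\begin{proof}[Proof of Corollary \ref{coro}]
We check Assumption \ref{assump}. In case (i), the Sobolev--Poincar\'e inequality gives $\omega(x,r)\leq Cr^{-1}\int_{B_r(x)}|\nabla a|$, and we apply Fubini's theorem. In case (ii), the set $\{2^{-j-1}\leq d<2^{-j}\}$ contributes at most $C\sup_{x\in U}\omega(x,r)$ to the integral, for every $r\in[2^{-j},2^{1-j}]$ and large $j$. These contributions are summable.
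\end{proof}

\section{Construction of singular Lipschitz solutions}\label{sec-exist}

Fix any $\xi_0\neq0$. We subtract $\xi_0\cdot x$ from the unknown, subtract an affine function from $F$, and make a linear change of variables. After this, $F$ is smooth near $0$, $A(0)=0$, and $D^2F(0)=I$. The set $E$ still meets a $C^1$ curve in positive length. After a rotation, the curve has a horizontal tangent at a density point of this intersection.

We modify $F$ outside a small disc so that it is smooth and $|D^2F-I|\leq\varepsilon_0$ everywhere, with $\varepsilon_0$ a small absolute constant. We shall construct a solution with $|\nabla u|\leq\delta$, where $\delta$ is so small that the modification plays no role. Constants in this section depend only on $F$ and on fixed cut-off functions.

\subsection{Auxiliary results}
Let $\chi$ be a smooth function on $\R$ with $|\chi'|\leq\delta$ and $|\chi''|\leq1$. Let $\Gamma$ be its graph, and let $\Omega^\pm$ be the regions above and below it. Fix a nonzero $\psi\in C_0^\infty(-1,0)$ with $0\leq\psi\leq1$, and put $\psi_i=\psi(\cdot-i)$. Let $\mathcal I\subset\{1,\dots,N\}$ have at least $N/2$ elements, and let $\varepsilon\in(0,1]$. For $b\in[0,1]^{\mathcal I}$, write $b(t)=\sum_ib_i\psi_i(t)$ and define the measure $\mu_b$ by
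\[
\int\varphi\,d\mu_b=\varepsilon\int_\R\varphi(t,\chi(t))\,b(t)\,dt .
\]

\begin{lemma}\label{lem-solve}
If $\delta$ is small, the equation $\Div A(\nabla u_b)=\mu_b$ has a solution with $\nabla u_b\in L^4(\R^2)$, unique up to a constant. For every $z$,
\begin{equation}\label{holder}
\|\nabla u_b\|_{C^{1/2}(\Omega^\pm\cap B_1(z))}\leq C\big(1+\|\nabla u_b\|_{L^4(B_8(z))}\big).
\end{equation}
Moreover, $\nabla u_b$ tends to zero at infinity, and $b\mapsto\nabla u_b$ is continuous into $L^\infty$.
\end{lemma}

\begin{proof}
The field $\xi=\nabla u_b$ must solve
\[
\xi=\frac{x}{2\pi|x|^2}*\mu_b-\nabla\Delta^{-1}\Div(A(\xi)-\xi).
\]
The first term is in $L^4$, and for small $\varepsilon_0$ the right-hand side is a contraction of $L^4$. This gives existence, uniqueness, and continuity into $L^4$.

In the coordinates $y=(x_1,x_2-\chi(x_1))$, the solution $\tilde u$ satisfies
\[
\Div\tilde A(y_1,\nabla\tilde u)=\partial_2\big(\varepsilon b(y_1)1_{\{y_2>0\}}\big),
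\]
with $|D_\eta\tilde A-I|\leq C(\varepsilon_0+\delta)$ and $|\partial_{y_1}\tilde A(y_1,\eta)|\leq C|\eta|$. The difference quotients of $\tilde u$ in $y_1$ solve linear equations whose matrices are close to $I$. The local $W^{1,4}$ estimate for such equations bounds $\partial_1\nabla\tilde u$ in $L^4$ by the right-hand side of \eqref{holder}.

Let $Y=\tilde A_2-\varepsilon b1_{\{y_2>0\}}$. Since $\partial_2Y=-\partial_1\tilde A_1$, the same bound holds for $\nabla Y$. Thus $\partial_1\tilde u$ and $Y$ are locally in $W^{1,4}\subset C^{1/2}$. Solving for $\partial_2\tilde u$ gives \eqref{holder}. The last two assertions follow by interpolating \eqref{holder} with the $L^4$ bounds.
\end{proof}

In the rest of this subsection we fix $b$ such that $u=u_b$ satisfies $\|\nabla u\|_\infty\leq\delta$.

Let $\lambda(\xi)$ be the root of $F_{11}+2F_{12}\lambda+F_{22}\lambda^2=0$ with positive imaginary part. By the existence of isothermal coordinates, near $0$ there is a smooth solution of
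\[
\partial_{\xi_1}Z+\bar\lambda\,\partial_{\xi_2}Z=0,\qquad Z(\xi)=\xi_1-i\xi_2+O(|\xi|^2).
\]
We take $\delta$ so small that $|Z(\xi)|\geq|\xi|/2$ for $|\xi|\leq\delta$. Away from $\Gamma$,
\[
\big(\partial_2-\lambda(\nabla u)\partial_1\big)Z(\nabla u)=\frac{\partial_{\xi_2}Z}{F_{22}}\Div A(\nabla u)=0 .
\]
This is a Beltrami equation with dilatation $O(\delta)$. Let $f=f_b$ be the quasiconformal homeomorphism of $\mathbb C$ that solves it and fixes $0$ and $1$; see \cite{AIM}. Then $Z(\nabla u)\circ f^{-1}$ is holomorphic off the curve $\Sigma=f(\Gamma)$. We parametrize $\Sigma$ by $\gamma(t)=f(t+i\chi(t))$.

We shall use the following known results.
\begin{itemize}
\item[(a)] (\cite{BTZ,DLM}) For every $\epsilon>0$ there is $\delta'>0$ with the following property. Let $\mathbb B(y,t)$ be a symmetric matrix on $\R^2_+$ with eigenvalues in $[1/2,2]$. Suppose that $t|\nabla\mathbb B|\leq\delta'$ and that $t|\nabla\mathbb B|^2\,dy\,dt$ is a Carleson measure of norm at most $\delta'$. Then the elliptic measure of $\Div(\mathbb B\nabla\,\cdot\,)$ with pole at infinity has a density $k$ with $\|\log k\|_{\rm BMO}\leq\epsilon$.
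\item[(b)] (\cite{Da82,Se}) Suppose that the welding homeomorphism $H$ of a quasicircle through $\infty$ is locally absolutely continuous and that $\|\log H'\|_{\rm BMO}$ is small enough. Then the curve is chord-arc with constant $2$. For such a curve, the moduli of the boundary derivatives of the Riemann maps from the half-planes are $A_\infty$ weights with uniform constants \cite{JK}.
\item[(c)] (\cite{Da84}, \cite[Chapter 2]{To}) Let $\Sigma$ be chord-arc with constant $2$. For a finite complex measure $\nu$ on $\mathbb C$, set
\[
\mathcal M\nu(w)=\sup_{r>0}\Big(\Big|\int_{|z-w|>r}\frac{d\nu(z)}{z-w}\Big|+\frac{|\nu|(B_r(w))}{r}\Big).
\]
Then $\cH(\{w\in\Sigma:\mathcal M\nu(w)>s\})\leq C\|\nu\|/s$ for all $s>0$.
\end{itemize}

\begin{lemma}\label{lem-chord}
If $\delta$ is small, then $\Sigma$ is chord-arc with constant $2$, $\gamma$ is locally absolutely continuous, and $|\gamma'|$ is an $A_\infty$ weight with uniform constants.
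\end{lemma}

\begin{proof}
{\bf Step 1: a Carleson estimate.} We use the change of variables and the integration by parts of \cite{KP}. Let $\Theta(y,t)=(y,t+\varrho_t*\chi(y))$, where $\varrho$ is an even mollifier. It maps $\R^2_+$ onto $\Omega^+$, with $|D\Theta-I|+t|D^2\Theta|\leq C\delta$, and $t|D^2\Theta|^2$ has Carleson norm at most $C\delta^2$. The components of $W=(\nabla u)\circ\Theta$ solve $\Div(\mathbb B\nabla W_k)=0$, where
\[
\mathbb B=\det D\Theta\;D\Theta^{-1}D^2F(W)D\Theta^{-T},\qquad|\nabla\mathbb B|\leq C(|\nabla W|+|D^2\Theta|).
\]
Interior estimates and \eqref{holder} give $t|\nabla W|\leq C\min\{\delta,t^{1/2}\}$, which justifies the integrations by parts below.

Let $\varphi$ be a cut-off function for a boundary disc of radius $r$. Test the equation for $W_k$ with $t\varphi^2W_k/\mathbb B_{22}$ and sum over $k$. With $Q=|W|^2/2$ and $S=\varphi^2\mathbb B_{21}/\mathbb B_{22}$, the terms in which the derivative falls on $t$ are
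\[
\int\varphi^2\partial_tQ=O(\delta^2r)\qquad\mbox{and}\qquad\int S\,\partial_yQ=\int t\,(\partial_yS\,\partial_tQ-\partial_tS\,\partial_yQ).
\]
Since $|W|\leq\delta$, we obtain
\[
\int t\varphi^2|\nabla W|^2\leq C\delta^2r+C\delta\int t|\nabla W|\big(\varphi|\nabla\varphi|+\varphi^2|\nabla W|+\varphi^2|D^2\Theta|\big).
\]
For small $\delta$, Young's inequality shows that $t|\nabla W|^2$ has Carleson norm at most $C\delta^2$. Hence (a) applies to $\widehat{\mathbb B}=\mathbb B/\sqrt{\det\mathbb B}$. The region $\Omega^-$ is treated in the same way.

{\bf Step 2: welding.} Let $\Psi_\pm$ map the upper and lower half-planes conformally onto $f(\Omega^\pm)$, fixing $\infty$, and put $H_\pm=\Psi_\pm^{-1}\circ\gamma$. Write $\Psi_+^{-1}\circ f\circ\Theta=G_1+iG_2$. The Beltrami equation reads $\widehat{\mathbb B}\nabla G_2=J\nabla G_1$. Thus $G_2$ is a positive solution of $\Div(\widehat{\mathbb B}\nabla G_2)=0$ which vanishes on the boundary, and its conormal derivative is $dH_+$. In other words, $dH_+$ is the elliptic measure with pole at infinity.

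By (a), $H_+$ is locally absolutely continuous and $\log H_+'$ is small in BMO. The same holds for $H_-$. In particular, $H_\pm'$ are $A_\infty$ weights with uniform constants. Homeomorphisms of $\R$ with $A_\infty$ derivative form a group and act boundedly on BMO \cite{Jo}. The welding $H=H_+\circ H_-^{-1}$ satisfies
\[
\log H'=(\log H_+'-\log H_-')\circ H_-^{-1},
\]
which is therefore small in BMO. Now (b) and $\gamma=\Psi_+\circ H_+$ give the lemma.
\end{proof}

From now on $\delta$ is fixed. Let $\xi^\pm(t)$ be the traces of $\nabla u$ on $\Gamma$, and let $n=(-\chi',1)$. By the proof of Lemma \ref{lem-solve}, $\xi^+-\xi^-$ is parallel to $n$, and $(A(\xi^+)-A(\xi^-))\cdot n=\varepsilon b(t)$. Consequently,
\[
Z(\xi^+)-Z(\xi^-)=\varepsilon m(t)b(t),\qquad
m=\frac{\int_0^1DZ(\xi^-+\tau(\xi^+-\xi^-))\,n\,d\tau}{\int_0^1D^2F(\xi^-+\tau(\xi^+-\xi^-))\,n\cdot n\,d\tau}.
\]
By \eqref{holder}, $\|m\|_{C^{1/2}(\R)}\leq C$. For $w\notin\Sigma$, define
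\[
K_i^b(w)=\frac1{2\pi\sqrt{-1}}\int_\R\frac{m(t)\psi_i(t)}{\gamma(t)-w}\,d\gamma(t).
\]
The function $Z(\n\nabla u)\circ f^{-1}$ is continuous up to both sides of $\Sigma$ and vanishes at infinity. Cauchy's formula therefore gives
\begin{equation}\label{cauchy}
Z(\nabla u_b)=\varepsilon\sum_ib_i\,K_i^b\circ f_b\quad\mbox{off}~\Gamma .
\end{equation}

\begin{lemma}\label{lem-dual}
There is $C_1\geq1$, independent of $N$, $\mathcal I$, $\chi$, $\varepsilon$, and $b$, such that the following set is nonempty:
\[
\mathcal K(b)=\Big\{\beta\in[0,1]^{\mathcal I}:\ \sum_i\beta_i\geq\frac N4,\quad\Big|\sum_i\beta_iK_i^b\Big|\leq C_1\ \mbox{off}~\Sigma\Big\}.
\]
\end{lemma}

\begin{proof}
Let $\ell_i$ be the length of $\Sigma_i=\gamma([i-1,i])$, and let $\ell=\sum_{i=1}^N\ell_i$. Since $f$ is quasisymmetric, the function $g_i=(m\psi_i)\circ\gamma^{-1}$ satisfies
\[
|g_i(w)-g_i(w')|\leq C(|w-w'|/\ell_i)^\kappa
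\]
for a uniform $\kappa\in(0,1)$. Take a bounded Whitney extension of $g_i$, supported in a disc of radius $C\ell_i$, with $|\nabla g_i|\leq C\ell_i^{-\kappa}\dist(\cdot,\Sigma)^{\kappa-1}$. As $\Sigma$ is chord-arc, $\int_{B_r}|\nabla g_i|\leq C\ell_i^{-\kappa}r^{1+\kappa}$ for every disc $B_r$. The Cauchy--Pompeiu formula in $f(\Omega^+)$ then gives $|K_i^b|\leq C$.

If $w_0\in\Sigma_i$ and $|w-w_0|>2\ell_i$, we also have
\[
K_i^b(w)=\frac{q_i}{w-w_0}+O\Big(\frac{\ell_i^2}{|w-w_0|^2}\Big),\qquad|q_i|\leq C\ell_i .
\]
Let $\nu$ be a complex measure with finite support off $\Sigma$ and $\|\nu\|\leq1$. The last two estimates imply
\[
\Big|\int K_i^b\,d\nu\Big|\leq C\ell_i\inf_{\Sigma_i}\mathcal M\nu .
\]
Call $i\in\mathcal I$ bad if $|\int K_i^b\,d\nu|>C_1\ell_i/\ell$. By (c), the bad arcs have total length at most $C\ell/C_1$. Since $|\gamma'|\in A_\infty$, at most $N/4$ indices are bad if $C_1$ is large. The indicator $\beta$ of the other indices in $\mathcal I$ satisfies
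\[
\sum_i\beta_i\geq N/4,\qquad\Big|\int\sum_i\beta_iK_i^b\,d\nu\Big|\leq C_1 .
\]
By the minimax theorem, for every finite set off $\Sigma$ there is a single $\beta\in[0,1]^{\mathcal I}$ with $\sum\beta_i\geq N/4$ and $|\sum\beta_iK_i^b|\leq C_1$ on that set. The lemma follows by compactness.
\end{proof}

\subsection{Proof of Theorem \ref{thm-exist}}
{\bf Step 1: a fixed point.} Take $\varepsilon=\delta/(4C_1)$. By Lemma \ref{lem-solve}, the function
\[
\tau(b)=\min\big\{1,\ (2-2\|\nabla u_b\|_\infty/\delta)_+\big\}
\]
is continuous on $[0,1]^{\mathcal I}$. Set $\mathcal T(b)=\tau(b)\mathcal K(b)$ if $\tau(b)>0$, and $\mathcal T(b)=\{0\}$ otherwise. These sets are convex, and they are nonempty by Lemma \ref{lem-dual}.

On the set where $\|\nabla u_b\|_\infty\leq\delta$, the function $m$ and the map $f_b$ depend continuously on $b$ with respect to locally uniform convergence \cite{AIM}. By Lemma \ref{lem-chord}, the variation of $\gamma$ on $[0,N]$ stays bounded. Hence $K_i^b(f_b(z))$ is continuous in $b$ for each $z\notin\Gamma$, and $\mathcal T$ has closed graph.

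Kakutani's theorem provides $b\in\mathcal T(b)$. If $\tau(b)=0$, then $b=0$, which is impossible because $\tau(0)=1$. So $b=\tau(b)\beta$ with $\beta\in\mathcal K(b)$. By \eqref{cauchy},
\[
\|\nabla u_b\|_\infty\leq2\|Z(\nabla u_b)\|_\infty\leq2C_1\varepsilon=\delta/2 .
\]
Therefore $\tau(b)=1$ and $\sum_ib_i\geq N/4$.

{\bf Step 2: passage to the limit.} We translate and dilate about the density point chosen at the beginning of the section. We may then assume that $E\supset\{(t,\chi_0(t)):t\in P\}$, where $\chi_0$ is $\delta$-Lipschitz on $\R$ and $P\subset[0,1]$ is compact with $|P|\geq1/2$.

Given $N$, apply Step 1 with
\[
\chi=\varrho*\big(N\chi_0(\cdot/N)\big),\qquad\mathcal I=\{1\leq i\leq N:[i-1,i]\cap NP\neq\emptyset\},
\]
and set $u_N(x)=(u_b(Nx)-u_b(0))/N$. Then $|\nabla u_N|\leq\delta/2$. The measure $\Div A(\nabla u_N)$ is nonnegative, has mass between $\frac\varepsilon4\int\psi$ and $\varepsilon$, and is supported within distance $C/N$ of $E$. A subsequence of $u_N$ converges locally uniformly to a function $u$ with $|\nabla u|\leq\delta/2$. By Lemma \ref{lem-compact}, $\Div A(\nabla u)$ is the weak limit of these measures. It is nonzero, nonnegative, and supported in $E$. This proves Theorem \ref{thm-exist}, and with it Theorem \ref{thm-main}. \qed

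\end{document}
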